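\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{conv}{Convention}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Wy}{\mathbb W}
\newcommand{\sO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bM}{\overline{\mathcal M}}
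\newcommand{\git}{/\!\!/}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Eff}{\mathrm{Eff}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ad}{\operatorname{ad}}

\title[A reduction theorem in quantum K-theory]{A reduction theorem in quantum K-theory and the abelian/non-abelian correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a free GIT quotient of a smooth projective variety $W$ by a connected reductive group. We show that a discrete Fourier transform of the equivariant K-theoretic $J$-function of $W$ parametrizes the genus-$0$ permutation-equivariant quantum K-theory of $X$. As applications, we prove the abelian/non-abelian correspondence for the cones of quantum K-theory, and a mirror theorem for non-split projective and Grassmann bundles.
\end{abstract}

\maketitle
\setcounter{section}{-1}

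\section{Introduction}

Computations on a quotient $X=W\git G=W^s/G$ are usually carried out on $W$, often after replacing $G$ by a maximal torus $T$. In K-theory this is justified by two facts.
\[
K_G(W)\to K(X)\ \text{is surjective, and}\ K(X)\to K(W^s/T)\ \text{is injective.}
\]
Thus every class on $X$ comes from $W$, and every identity between such classes can be checked using only the torus.

This paper is about quantum K-theory (QK) in genus $0$ \cite{Lee,Giv}, where neither map is directly available. A curve in $X$ carries a $G$-bundle, and it lifts to $W$ only when that bundle is trivial. One still hopes for a statement of the shape
\[
\text{QK}(W\git G)\ \text{is a Fourier transform of}\ \text{QK}_T(W),
\]
where the transform is a sum over the degrees of the bundles. For quantum cohomology, Iritani and Sanda made this precise in their reduction conjecture \cite{I2,I3}. A second hope is
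\[
\text{QK}(W\git G)\ \text{is a modification of the Weyl-invariant part of}\ \text{QK}(W\git T).
\]
This is the abelian/non-abelian correspondence. It was conjectured for cohomology in \cite{BCK,CKS}, and formulated in terms of Givental's cone in \cite{CLS}.

The following is known in K-theory. When $W$ is affine, the wall-crossing theorem of Zhang and Zhou \cite{ZZ} places the quasimap $I$-function on the cone of $X$, and Wen \cite{Wen} abelianized this function. Givental and Yan \cite{GY} proved a correspondence of cones for Grassmannians, and Yan \cite{Ya} did so for flag varieties of type A. Huq-Kuruvilla \cite{HK} conjectured a version for twisted rings, and suggested that \cite{CKS} should also have a K-theoretic counterpart. For projective $W$, Gonz\'alez and Woodward \cite{GW} constructed a quantum Kirwan map in the ordinary (not permutation-equivariant) theory, proved a localized adiabatic limit theorem, and compared the gauged potentials of $G$ and $T$. Gonz\'alez \cite{Go} recently showed that the linearization of this map turns the shift operator of a \emph{central} cocharacter into a Novikov monomial. As far as we know, neither of the two statements above has been proved in K-theory for general $W$ and $G$. Even the mirror theorems for non-split bundles \cite{IK,CK} have had no K-theoretic version.

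We prove both statements for every connected reductive group and every free quotient, with arbitrary algebraic descendant inputs. The tool is a moduli space of gauged maps whose domain carries a vector field. It is a virtually smooth variant of Woodward's space of affine gauged maps \cite{Wo}. Localization on it gives a criterion for a series to lie on the cone of $X$ (Theorem \ref{thm:crit}), and this criterion does not mention $W$ or $G$. Relating genus-$0$ theories by matching localization residues on auxiliary moduli spaces is a known technique; see \cite{CJR,Fan,Wa}.

\subsection{Statements of results}
We work over $\C$. All K-groups are algebraic and have rational coefficients, and $e(E)=\sum_i(-1)^i\wedge^iE^\vee$. Homology is taken modulo torsion. Let $G$ be a connected reductive group, with maximal torus $T$ and Weyl group $\Wy$.

\begin{conv}\label{conv}
$W$ is a smooth connected $G$-variety with an ample linearized line bundle $H$. It is projective or, more generally, projective over $W_0=\operatorname{Spec}H^0(W,\sO)$, and some cocharacter of $T$ contracts $W_0$ to a point. The semistable locus $W^s$ is nonempty and $G$ acts freely on it.
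\end{conv}

Then $X=W^s/G$ is smooth and projective. Choose the Borel subgroup $B\supset T$ for which the weights of $\mathfrak g/\mathfrak b$ are the positive roots. Denote by
\[
\kappa:K_T(W)\to K(W^s/T)=K(W^s/B),\qquad \pi:W^s/B\to X
\]
the restriction and the projection.

A class $\beta\in H_2^T(W)$ has images $k(\beta)\in H_2(BT)=\operatorname{Hom}(\C^*,T)$ and $\bar\beta\in H_2^G(W)$. The kernel of $k$ is $H_2(W)$, and each component $Z$ of $W^T$ gives a section $\sigma_Z$ of $k$. Curve classes of $X$ are recorded by their images in $H_2^G(W)$.

Let $J_X(t)$ be the permutation-equivariant $J$-function, and let the cone $\cL_X$ be the set of its values. Let $J_W(t)$ be the $T$-equivariant $J$-function of $W$. These are series in Novikov variables $Q$ and in auxiliary parameters (Section \ref{sec:cone}). Their coefficients are rational in $q$, and we expand them at $q=0$. The restrictions $J_W(t)|_Z$ have coefficients that are rational in $q$ and in the characters $\lambda^\chi$ of $T$.

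For a bundle $E$ and $a\in\Z$, put $(E)_a=\prod_{j\le a}e(Eq^{-j})/\prod_{j\le0}e(Eq^{-j})$. Let $N_{Z,\chi}$ be the part of weight $\chi$ of the normal bundle $N_Z$. The shift operator of a cocharacter $k$ is given by
\begin{equation}\label{eq:shift}
(\cS^kf)|_Z=\frac{Q^{\sigma_Z(k)}}{\prod_\chi(N_{Z,\chi})_{\chi(k)}}\;f|_Z(\lambda q^{-k}),
\end{equation}
where the substitution is $\lambda^\chi\mapsto\lambda^\chi q^{-\chi(k)}$. One has $\cS^k\cS^{k'}=\cS^{k+k'}$. Finally, put
\begin{equation}\label{eq:omega}
\omega_k=\prod_{\alpha>0}(-\lambda^{-\alpha})^{\alpha(k)}\,q^{\alpha(k)(\alpha(k)-1)/2}\,(1-\lambda^{-\alpha}q^{\alpha(k)}).
\end{equation}

\begin{theo}\label{thm:main}
Let $t$ be an input with coefficients in $K_G(W)[q^{\pm1}]$. For each $k$, the coefficients of $\cS^kJ_W(t)$ lie in $K_T(W)(\!(q)\!)$. After replacing $Q^\beta$ by $Q^{\bar\beta}$, the series
\[
I(t)=\frac1{|\Wy|}\,\pi_*\sum_{k\in\operatorname{Hom}(\C^*,T)}\kappa\big(\omega_k\,\cS^kJ_W(t)\big)
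\]
is a well-defined point of $\cL_X$. Every point of $\cL_X$ has this form.
\end{theo}

For a torus, $\omega_k=1$ and this is the K-theoretic form of the reduction conjecture. It applies, for example, to the blow-up of any smooth projective $M$ along a smooth centre $Z$, which is a free $\C^*$-quotient of $Bl_{Z\times0}(M\times\Pp^1)$. Here is a more explicit case.

\begin{cor}\label{cor:bundle}
Let $V$ be a vector bundle on a smooth projective variety $M$, with $V^\vee$ globally generated. Let $J(\lambda_1,\dots,\lambda_r)$ be a value of the $J$-function of the total space of $\bigoplus_{i=1}^rV\lambda_i$ at a $GL_r$-equivariant input. Let $\pi:Fl\to Gr(r,V)$ be the flag bundle of the tautological subbundle, and let $U_1,\dots,U_r$ be the successive quotients of the flag. Then
\[
\frac1{r!}\,\pi_*\sum_{k\in\N^r}Q^{|k|}\,\omega_k\big|_{\lambda_i=U_i^{-1}}\;
\frac{J(U_1^{-1}q^{-k_1},\dots,U_r^{-1}q^{-k_r})}{\prod_{i=1}^r\prod_{j=1}^{k_i}e(V\otimes U_i^{-1}q^{-j})}
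\]
lies on $\cL_{Gr(r,V)}$.
\end{cor}

Any $V$ satisfies the hypothesis after a twist by a line bundle. Our main application involves only the two quotients, and not the quantum K-theory of $W$.

\begin{theo}\label{thm:ab}
Suppose that $W$ is projective, and that $T$ also acts freely on its semistable locus. Put $Y=W\git T$, so that $W^s/T$ is open in $Y$. Let $F=\sum_\beta F_\beta Q^\beta$ be any point of $\cL_Y$ which is Weyl-invariant, that is, $w(F_\beta)=F_{w\beta}$. Then
\[
\mathsf M(F)=\frac1{|\Wy|}\,\pi_*\sum_\beta Q^{\bar\beta}\,\big(\omega_{k(\beta)}F_\beta\big)\big|_{W^s/T}
\]
lies on $\cL_X$. Every point of $\cL_X$ is obtained, to any finite order, by specializing the auxiliary parameters in such a series.
\end{theo}

\begin{rmk}
Theorem \ref{thm:ab} includes the case of a representation $V$ with projective quotient $V\git_\theta T$. Take $W=\Pp(V\oplus\C)$, and twist $\sO(N)$ by $\theta$ with $N\gg0$. This does not change the semistable loci.
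\end{rmk}

\begin{rmk}
The power of $q$ in \eqref{eq:omega} is quadratic in $k$, a feature with no counterpart in cohomology. To handle it we use a symmetry of the equivariant cone (Proposition \ref{prop:hecke}). Already for a point, this symmetry is a case of the theorem of Kontsevich and Soibelman on admissible series.
\end{rmk}

\subsection{Some further questions}
We use the freeness of the action to get an evaluation map to a variety, and genus $0$ to control the vector field.

\begin{ques}
Do Theorems \ref{thm:main} and \ref{thm:ab} extend to orbifold quotients, to non-algebraic classes in topological K-theory, or to higher genus?
\end{ques}

The conjecture of \cite{HK} concerns a limit of twisted small quantum K-rings. It is a different statement from Theorem \ref{thm:ab}, and we do not settle it.

\begin{ques}
Under what hypotheses does that limit exist, and when can the conjecture be deduced from Theorem \ref{thm:ab}?
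\end{ques}

\subsection{Structure of the paper}
Section \ref{sec:moduli} constructs the moduli space and proves that it is proper. Section \ref{sec:loc} applies localization to it, and proves Theorem \ref{thm:main} and Corollary \ref{cor:bundle}. Theorem \ref{thm:ab} is proved in Section \ref{sec:ab}. Appendix \ref{app:K} collects facts about K-theory, and Appendix \ref{app:normal} computes the virtual normal bundles.

\section{Gauged maps with a vector field}\label{sec:moduli}

Besides the data of Convention \ref{conv}, we allow a torus $A$ acting on $(W,H)$ and commuting with $G$. We also fix cocharacters $a_1,\dots,a_m$ of $A$. Only two cases will be used: either $A$ is trivial, or $G$ is trivial and $W=X$ is projective. Marked points come in $m$ colours.

Let $(C,x_0)$ be a one-pointed prestable curve of genus $0$, and put $\cT=\omega_C^{-1}(-2x_0)$. Given $v\in H^0(C,\cT)$, we call a point of $C\setminus\{x_0\}$ \emph{active} if $v$ does not vanish there. A \emph{leaf} is a component on which $v$ is not identically zero.

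\begin{lem}\label{lem:shape}
If $C$ is reducible, each leaf has exactly one node and does not contain $x_0$. In all cases a leaf is a $\Pp^1$ with $v=\partial_x$, where $\infty$ is the node or $x_0$. Its active locus is the affine line.
\end{lem}
\begin{proof}
The irreducible case is clear. On a component with $l$ nodes, $\cT$ has degree $-l$ if the component contains $x_0$, and degree $2-l$ otherwise. So in the reducible case $v$ vanishes on the component of $x_0$. Follow a path from there to a leaf, and let $D$ be the first leaf on the path. Then $v$ vanishes at the node $y$ through which the path enters $D$. Hence $2-l\ge1$, so $l=1$ and the path ends at $D$. Moreover $v|_D$ is a nonzero section of $\cT|_D(-y)=T_D(-2y)$.
\end{proof}

A \emph{gauged map} on $C$ consists of the following data.
\begin{itemize}
\item A principal $G$-bundle $\cP$ on $C$.
\item A prestable curve $\tilde C$ of genus $0$ with coloured markings $p_i$, and a map $\rho:\tilde C\to C$ which contracts some trees to smooth points and is an isomorphism elsewhere.
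\item A stable map $u$, lifting $\rho$, from $(\tilde C,p_i)$ to the $W$-bundle associated with $\cP$ and with the $A$-bundle $\bigotimes_ia_{j(i)}\big(\sO_C(\rho(p_i))\big)$. Here $j(i)$ is the colour of $p_i$.
\end{itemize}
A point of $C$ is a \emph{base point} if it is the image of a contracted tree, of a marking, or of a point that $u$ sends outside $W^s$. Away from the base points the $A$-bundle is trivialized, and we get a map $f$ to $X$ with $\cP=f^*W^s$. When the base points are finitely many smooth points, $f$ extends to $C$.

\begin{defi}\label{def:stable}
A curve $(C,x_0,v)$ with a gauged map is \emph{stable} if
\begin{enumerate}
\item every base point is active, and
\item every component of $C$ on which $f$ is constant contains a base point or has at least three special points (nodes or $x_0$).
\end{enumerate}
Its \emph{type} is $\gamma=(\beta,n)$, where $\beta\in H_2^{G\times A}(W)$ is the degree of $u$, and $n\in\N^m$ counts the markings of each colour.
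\end{defi}

Let $\cM_\gamma$ be the stack of stable objects of type $\gamma$, with the markings of each colour unordered. It has an evaluation map $\ev_0:\cM_\gamma\to X$. The group $\C^*$ acts by scaling $v$, and this action commutes with $A$.

\begin{theo}\label{thm:proper}
The stack $\cM_\gamma$ is a proper Deligne--Mumford stack with a natural quasi-smooth derived structure. There is an integer $c>0$ such that $\deg\gamma=H\cdot\beta+c|n|$ is positive whenever $\cM_\gamma\neq\emptyset$. Only finitely many such $\gamma$ have a given degree.
\end{theo}

The proof takes up the rest of this section.

\subsection{The derived structure}
The base locus is closed in the universal curve, and the active locus is open. So condition (1) is open. It forces the base locus to be finite, since the active locus is affine. Given (1), condition (2) says exactly that the automorphism group is finite. Indeed, an automorphism acts on a leaf by a translation, and an automorphism of $\cP$ that preserves $u$ is trivial because the action on $W^s$ is free. So (2) is open as well.

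Restrict to contractions $\rho$ that are isomorphisms near $x_0$. They form a stack which is \'etale over the stack of prestable curves $(\tilde C,x_0,p_i)$. This is because the contraction is defined by a line bundle, which deforms uniquely with $\tilde C$. Adding the bundle $\cP$ gives a smooth Artin stack. Over it, $v$ and $u$ are sections of smooth schemes over the curves $C$ and $\tilde C$. We give $\cM_\gamma$ the structure of an open substack of the derived stack of such sections, as is done for stable maps in \cite{STV}. Its tangent complex is an iterated extension of
\begin{equation}\label{eq:tangent}
\mathrm{Def}(\tilde C,x_0,p_i),\qquad R\Gamma(C,\ad\cP)[1],\qquad R\Gamma(\tilde C,u^*T_W),\qquad R\Gamma(C,\cT),
\end{equation}
where $\mathrm{Def}$ is the tangent complex of the stack of prestable curves. Hence $\cM_\gamma$ is quasi-smooth. From now on all moduli stacks and fibre products are derived, so the virtual structure sheaf is simply the structure sheaf.

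\subsection{Boundedness}
After replacing $H$ by a power, embed $W$ equivariantly in $\Pp(V_1)\times V_0$ with $H=\sO(1)$, where the $V_i$ are representations. A lift to $V_1\oplus V_0$ of a point of $W^s$ has closed orbit and finite stabilizer. By the Hilbert--Mumford criterion, for each $k\ne0$ some $T$-weight $\chi$ of the lift has $\chi(k)<0$. There are only finitely many sets of weights. So there is $c_1>0$, independent of the point and of $k$, such that some weight has $\chi(k)\le-c_1|k|$.

Let $D\cong\Pp^1$ be a component of $C$ with $n_D$ markings over it. By Grothendieck's theorem, $\cP|_D$ is induced from $\sO(1)$ by a cocharacter $k$. Let $h$ be the $H$-degree of $u$ on the copy of $D$ in $\tilde C$. The coordinates of $u$ of weight $\chi$ are sections of line bundles of degree $\chi(k)+h+O(n_D)$ for $V_1$, and of degree $\chi(k)+O(n_D)$ for $V_0$. A general point of $D$ is sent to $W^s$, and a nonzero section has nonnegative degree. Therefore
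\[
c_1|k|\le\max(h,0)+O(n_D).
\]
Some coordinate in $V_1$ is nonzero. So if $h<0$, this inequality also gives $h\ge-O(n_D)$. If $n_D=0$, then $h\geq0$, and $h=0$ forces $k=0$ and $u$ to be constant on $D$. Each contracted tree has nonnegative degree, and it has positive degree unless it carries markings.

It follows that for large $c$, each component of $C$ contributes nonnegatively to $\deg\gamma$. It contributes positively if it contains a base point or $f$ is nonconstant on it. By stability, $\deg\gamma$ is positive and bounds the number of components. It also bounds the cocharacters $k$, so the bundles lie in a bounded family. Stable maps of bounded degree to a bounded family of $W$-bundles are bounded. Thus $\bigsqcup_{\deg\gamma\le N}\cM_\gamma$ has finite type.

\subsection{The valuative criterion}
Let $R$ be a complete discrete valuation ring with residue field $\C$ and fraction field $K$. We freely pass to finite extensions. The first step uses Hartogs' theorem in the same way as \cite{CKM}.

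\begin{lem}\label{lem:fill}
Let $\cC$ be a prestable curve over $R$. Let $\Xi\subset\cC$ be a closed subset of the smooth locus, finite over $R$, and let $f:\cC\setminus\Xi\to X$ be a morphism. A gauged map on $\cC_K$ which has its base points in $\Xi$ and induces $f$ extends uniquely to a gauged map on $\cC$ with the same two properties.
\end{lem}
\begin{proof}
The given bundle on $\cC_K$ and the bundle $f^*W^s$ glue to a $G$-bundle on the complement of finitely many regular closed points of the surface $\cC$. Since $G$ is reductive, this bundle extends uniquely \cite[Th\'eor\`eme 6.13]{CTS}. The $A$-bundle extends by taking the closures of the points $\rho(p_i)$. The induced section of the $W_0$-bundle extends by Hartogs' theorem. As $W\to W_0$ is projective, the stable map $u$ has a unique stable limit.

Over $\cC\setminus\Xi$, this limit has no markings and factors through the section given by $f$. A tree contracted by $\rho$ to a point there would be contracted by $u$. It would also meet the rest of the curve in at most two points, so it would be unstable. Hence $\rho$ is an isomorphism over $\cC\setminus\Xi$.
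\end{proof}

\begin{lem}\label{lem:disc}
A stable object over $K$ with $C_K=\Pp^1$, $x_0=\infty$ and $v=\partial_x$ has a unique stable extension over $R$.
\end{lem}
\begin{proof}
We use the standard description of the prestable models of $(\Pp^1_K,\infty)$; see \cite{BPR}. They correspond to the finite nonempty sets $\Sigma$ of closed discs in $\bar K$ that are closed under joins. Here the join of two discs is the smallest disc containing both. The discs index the components of the special fibre of the model $\cC_\Sigma$.

On the component of the disc $|x-a|\le|b|$, the function $y=(x-a)/b$ is a coordinate and $v=b^{-1}\partial_y$. Since $\cC_\Sigma$ is normal, $v$ extends exactly when all discs in $\Sigma$ have radius at least $1$. Assume this. The leaves of the special fibre are then the discs of radius $1$. The active points are the reductions of the open unit discs inside them.

Let $\Sigma_f$ be the finite set of discs on whose components $f:\Pp^1_K\to X$ has nonconstant reduction. By normality, $f$ is regular at a closed point of $\cC_\Sigma$ exactly when no disc of $\Sigma_f\setminus\Sigma$ reduces to that point. Let $\Xi$ be the union of the indeterminacy points of $f$ and the closures of the base points. The base locus of any extension contains $\Xi$. Conversely, if $\Xi$ is active, Lemma \ref{lem:fill} gives a unique extension with active base points, and its base locus is $\Xi$.

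Let $\Sigma_*$ consist of the discs in $\Sigma_f$ of radius at least $1$, together with the closed unit discs that contain a base point or a smaller disc from $\Sigma_f$. This set is nonempty because the generic fibre is stable. By the above, condition (1) of Definition \ref{def:stable} can be met exactly when $\Sigma\supset\Sigma_*$.

Now consider condition (2). A unit disc satisfies it exactly when it belongs to $\Sigma_*$. A larger disc satisfies it exactly when it belongs to $\Sigma_*$ or is the join of two smaller discs of $\Sigma$. So the extension is stable if and only if $\Sigma$ is the closure of $\Sigma_*$ under joins.
\end{proof}

Consider now any other stable object over $K$. By Lemma \ref{lem:shape}, it consists of a stable map $(C^0,x_0,y_1,\dots,y_r)\to X$ on which $v=0$, with leaves attached at the points $y_j$. Each leaf, rooted at $y_j$, is an object as in Lemma \ref{lem:disc}. Take the stable limits of all these pieces and glue them, extending $v$ by zero. This gives a stable extension.

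Conversely, the nodes $y_j$ persist in any stable extension and cut it into pieces. The section $v$ vanishes on the closure of $C^0$, and hence along the nodes $y_j$. So the pieces are stable extensions of the pieces over $K$, and they are unique. This proves Theorem \ref{thm:proper}.

\section{Consequences via localization}\label{sec:loc}

\subsection{Permutation-equivariant quantum K-theory}\label{sec:cone}
A \emph{ground monoid} for $X$ is a commutative monoid $\Gamma$ with a homomorphism $\deg:\Gamma\to\N$ that has finite fibres and trivial kernel. It also receives a homomorphism, with finite fibres, from the monoid generated by the classes of rational curves in $X$. We write its elements as monomials $Q^\gamma$. We use $[\![\Gamma]\!]$ for formal series and $[\![\Gamma]\!]_+$ for those without constant term.

By Theorem \ref{thm:proper}, the types of stable objects generate a ground monoid. For $A$ trivial, let $\Eff(W,G)$ be the monoid generated by their degrees $\beta$. In Theorem \ref{thm:main}, $\Gamma$ is any ground monoid that receives a homomorphism with finite fibres from $\Eff(W,G)$.

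An \emph{input} is an element $t\in K_A(X)[q^{\pm1}][\![\Gamma]\!]_+$. Substituting the cotangent lines $L_i$ for $q$ at $n$ markings gives an $S_n$-equivariant class $t(L)^{\boxtimes n}$ (Appendix \ref{app:K}). Following Givental \cite{Giv}, define
\begin{equation}\label{eq:J}
J_X(t)=1-q+t+\sum_{n,d}Q^d\,\ev_{0*}\Big(\frac{t(L)^{\boxtimes n}}{1-qL_0}\Big).
\end{equation}
The push-forward is from $[\bM_{0,1+n}(X,d)/S_n]$, and the sum is over stable pairs $(n,d)$. The set of values of $J_X$ is the cone $\cL_X$. The same formula defines $J_W$, since $\ev_0$ is proper also for $W$.

\begin{rmk}
Givental allows coefficients in a $\lambda$-algebra. His correlators are polynomials in the Adams operations of these coefficients. By the splitting principle for $\lambda$-rings, they are determined by their values on sums of monomials. So we use only monomials.
\end{rmk}

The coefficient of $Q^\gamma$ in $J_X(t)$ is $t_\gamma$ plus a function of the coefficients of $t$ of lower degree. We refer to this property as \emph{triangularity}. It shows that $J_X(t)$ determines $t$. It also shows that if two points of $\cL_X$ agree in degrees less than $N$, then in degree $N$ they differ by Laurent polynomials in $q$.

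Every input agrees, up to any given degree, with a specialization $s_j=Q^{\gamma_j}$ of an input $\sum_{j=1}^ms_jt_j$ in which the $s_j$ are independent variables. So it will be enough to treat inputs of the latter form.

\subsection{The fixed loci}
Take $t=\sum_js_jt_j$ with $t_j\in K_{G\times A}(W)[q^{\pm1}]$, and write $Q^\gamma=Q^\beta s^n$. Inserting $t_j$ at the markings of colour $j$ gives a class $t(L)^{\boxtimes n}$ on $\cM_\gamma$, equivariant for $A\times\C^*$.

Let $F_\gamma\subset\cM_\gamma$ be the part of the $\C^*$-fixed locus on which $C$ is a single leaf. Denote its virtual normal bundle by $N_F$, and put $F=\bigsqcup F_\gamma$. On such a leaf, $f$ is constant and there is exactly one base point. We place that point at $x=0$, and let $q$ be the character of the cotangent line of $C$ there. Define
\begin{equation}\label{eq:I}
\cI(t)=1-q+\sum_\gamma Q^\gamma\,\ev_{0*}\Big(\frac{t(L)^{\boxtimes n}|_{F_\gamma}}{e(N_F)}\Big).
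\end{equation}

On $\bM_{0,1+r}(X,d)$, with markings $x_0,y_1,\dots,y_r$, put
\[
\mathcal V_r=R\Gamma\big(C,\omega_C^{-1}(-2x_0-y_1-\dots-y_r)\big).
\]
The next proposition is proved in Appendix \ref{app:tree}.

\begin{prop}\label{prop:fixed}
The fixed locus of $\bigsqcup_\gamma\cM_\gamma$ is the disjoint union of $F$ and the stacks
\[
F_{r,d}=\big[\big(\bM_{0,1+r}(X,d)\times_{X^r}F^r\big)/S_r\big],\qquad (r,d)\ \text{stable}.
\]
The virtual normal bundle of $F_{r,d}$ has class $\bigoplus_{j}\mathrm{pr}_j^*N_F\ \oplus\ \bigoplus_jqL_j^{-1}\ \oplus\ q\mathcal V_r$.
\end{prop}

For $g\in K_A(X)(\!(q)\!)[\![\Gamma]\!]_+$, define
\begin{equation}\label{eq:Phi}
\Phi_X(1-q+g)=g+\sum_{r,d}Q^d\,\ev_{0*}\Big(\frac{\ev^*(g^{\boxtimes r})}{e\big(\bigoplus_jqL_j^{-1}\big)\,e(q\mathcal V_r)}\Big).
\end{equation}
The push-forward is from $[\bM_{0,1+r}(X,d)/S_r]$, and $\ev$ is evaluation at $y_1,\dots,y_r$. In $g^{\boxtimes r}$ the variable $q$ is kept, and is not replaced by a cotangent line. The operator $\Phi_X$ depends only on $X$. It is triangular, because every term with $r=1$ has $d\ne0$. In particular it is injective.

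\begin{prop}\label{prop:poly}
The coefficients of $\Phi_X(\cI(t))$ are Laurent polynomials in $q$.
\end{prop}
\begin{proof}
Since $\cM_\gamma$ is proper and $\C^*$ acts trivially on $X$, the series
\[
\sum_\gamma Q^\gamma\,\ev_{0*}\big(t(L)^{\boxtimes n}\big)
\]
has coefficients in $K_A(X)[q^{\pm1}]$. We compute it by the localization formula \eqref{eq:loc}. The locus $F$ contributes $g=\cI(t)-(1-q)$.

Let $\xi$ be the integrand in \eqref{eq:I}, summed over $\gamma$, so that $\ev_{0*}\xi=g$. On $F_{r,d}$, the insertions and the factor $1/e(\bigoplus_j\mathrm{pr}_j^*N_F)$ together give $\xi^{\boxtimes r}$. By base change and the K\"unneth formula, its push-forward to $[\bM_{0,1+r}(X,d)/S_r]$ is $\ev^*(g^{\boxtimes r})$. The other two parts of the normal bundle are pulled back from that stack. So $F_{r,d}$ contributes the corresponding term of \eqref{eq:Phi}.
\end{proof}

\subsection{The contribution of a single leaf}
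For a cocharacter $k$ of $T$, let $E_k\to\Pp^1$ be the $W$-bundle induced by $k$ from $\sO(0)$, the line bundle of the divisor $0$. It is trivialized away from $0$. Using this trivialization, lift the rotation of $\Pp^1$ so that it acts trivially on the fibre $W$ over $\infty$.

Let $\beta$ be a class with $k(\beta)=k$. Consider the stable maps to $E_k$ of section class $\beta$, with $n$ coloured markings, which have no markings or vertical components over $\infty$. Let $F_{\beta,n}$ be the locus fixed by the rotation, and $N$ its virtual normal bundle.

The evaluation map $\ev_\infty:F_{\beta,n}\to W$ is proper. To see this, note that a fixed map is constant over $\Pp^1\setminus\{0\}$. If its value extends over a valuation ring, the proof of Lemma \ref{lem:fill} gives a unique limit with no markings or vertical components away from $0$. So for $t_j\in K_T(W)[q^{\pm1}]$ we can define
\[
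\cJ_\beta=(1-q)\sum_ns^n\,\ev_{\infty*}\Big(\frac{t(L)^{\boxtimes n}}{e(N)}\Big)\ \in K_T(W)(\!(q)\!)[\![s]\!].
\]

\begin{lem}\label{lem:shift}
We have $\sum_{k(\beta)=k}Q^\beta\cJ_\beta=\cS^kJ_W(t)$.
\end{lem}

This is the K-theoretic version of a computation of Iritani \cite{I1}, and it is proved in Appendix \ref{app:leaf}. It holds for any torus acting on a projective $W$, in particular for $A$.

Let $\cG$ be the stack of gauged maps on the parametrized line $\Pp^1$ for which $\infty$ is not a base point. Leave out the constant maps without base points. The open substack of $\bigsqcup\cM_\gamma$ on which $C$ is a single leaf is then $[\cG/\mathbb G_a]$, with $\mathbb G_a$ acting by translations. Scaling $v$ corresponds to rotating $\Pp^1$. The Lie algebra of $\mathbb G_a$ has character $q^{-1}$, so
\begin{equation}\label{eq:transl}
F=\cG^{\C^*},\qquad \frac1{e(N_F)}=\frac{1-q}{e(N_{F/\cG})}.
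\end{equation}

\begin{lem}\label{lem:Gtrivial}
Suppose that $G$ is trivial. Write $J_X(t)=\sum_ns^nJ^{(n)}$ and $a(n)=\sum_jn_ja_j$. Then
\[
\cI(t)=\sum_ns^n\,\cS^{a(n)}J^{(n)}.
\]
In particular, $\cI(t)=J_X(t)$ if all $a_j$ vanish.
\end{lem}
\begin{proof}
The positions $\rho(p_i)$ give an equivariant map to a power of the affine line. So they all equal $0$ on the fixed locus, and there the $W$-bundle is $E_{a(n)}$. The fixed locus and the class of its normal bundle are therefore those of the $F_{\beta,n}$ with $k(\beta)=a(n)$. Now apply \eqref{eq:transl} and Lemma \ref{lem:shift}.
\end{proof}

The next argument follows Webb's abelianization of quasimap $I$-functions \cite{We}.

\begin{lem}\label{lem:abel}
Suppose that $A$ is trivial. Then $\cI(t)$ equals the series $I(t)$ of Theorem \ref{thm:main}.
\end{lem}
\begin{proof}
At a fixed point of $\cG$, the map $u$ trivializes $\cP$ away from $0$. The rotation therefore lifts to $\cP$ in a unique way that preserves $u$, and it acts trivially on the fibre over $\infty$. The fixed points of loop rotation on the affine Grassmannian are the $G$-orbits of the cocharacters. So $\cP$ is equivariantly induced from $\sO(0)$ by a cocharacter $k$, unique up to $\Wy$. Its equivariant automorphism group is the parabolic subgroup $P_k$ with roots $\{\alpha:\alpha(k)\geq0\}$, acting on the fibre over $\infty$ through $P_k\subset G$. The fixed part of $R\Gamma(\ad\cP)$ is $\mathfrak p_k$, in degree $0$.

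Choose one $k$ in each Weyl orbit. Comparing points, automorphisms and tangent complexes, we find that $F$ is the disjoint union of the stacks
\[
\big[(F_{\beta,n}\times_WW^s)/P_k\big],\qquad k(\beta)=k,\quad(\beta,n)\neq0.
\]
The normal bundle in $\cG$ is $N-R\Gamma(\ad\cP)^{\rm mov}$. The class $\cJ_\beta$ is $P_k$-equivariant. So by \eqref{eq:transl}, the contribution of $\beta$ to $\cI(t)$ is the restriction to $W^s$ of
\[
\Theta_\beta=\Ind_{P_k}^G\big(\cJ_\beta\cdot e(R\Gamma(\ad\cP)^{\rm mov})\big)\in K_G(W)(\!(q)\!)[\![s]\!].
\]
The omitted case $(\beta,n)=0$ accounts for the term $1-q$ in \eqref{eq:I}.

Put $\Delta_k=\prod_\alpha(\lambda^\alpha)_{\alpha(k)}$, where the product is over all roots. By \eqref{eq:line}, the restriction of $e(R\Gamma(\ad\cP)^{\rm mov})$ to $T$ is $\Delta_k\,e(\mathfrak g/\mathfrak p_k)$. Since $t$ is $G$-equivariant, $w(\cJ_\beta)=\cJ_{w\beta}$. Lemma \ref{lem:weyl} then gives
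\[
\Res_T\Theta_\beta=\sum_{w\in\Wy/\Wy_k}\Delta_{wk}\,\cJ_{w\beta}.
\]
Pairing the roots $\alpha$ and $-\alpha$ shows that $\omega_0\Delta_k=\omega_k$. As $K_T(W)$ is torsion free over $R(T)$, another application of Lemma \ref{lem:weyl} gives
\[
\Theta_\beta=\frac1{|\Wy|}\Ind_B^G\sum_{w\in\Wy/\Wy_k}\omega_{wk}\,\cJ_{w\beta}.
\]
Restriction to $W^s$ turns $\Ind_B^G$ into $\pi_*$. Each class in $H_2^T(W)$ occurs exactly once as some $w\beta$.

Finally, $\kappa(\cJ_\beta)$ vanishes unless $\ev_\infty(F_{\beta,n})$ meets $W^s$ for some $n$. By the boundedness argument of Section \ref{sec:moduli}, only finitely many such $\beta$ have a given $H$-degree. They satisfy $\bar\beta\in\Eff(W,G)$, and their degree is positive unless $\beta=0$. So the sum is well defined, and Lemma \ref{lem:shift} identifies it with $I(t)$.
\end{proof}

\subsection{Theorem \ref{thm:main} and other consequences}
We now compare the residues for $(W,G)$ with those for the trivial presentation of $X$.

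\begin{theo}\label{thm:crit}
Let $X$ be a smooth projective variety with an action of a torus $A$. A series $f\in1-q+K_A(X)(\!(q)\!)[\![\Gamma]\!]_+$ lies on $\cL_X$ if and only if all coefficients of $\Phi_X(f)$ are Laurent polynomials in $q$.
\end{theo}
\begin{proof}
Apply Proposition \ref{prop:poly} and Lemma \ref{lem:Gtrivial} with $G$ trivial and all $a_j=0$. They show that $\Phi_X(J_X(t))$ has Laurent polynomial coefficients for every input $t$. Thus $\Phi_X\circ J_X$ maps the set of inputs to itself. It is triangular, hence bijective. If $\Phi_X(f)$ has Laurent polynomial coefficients, it therefore equals $\Phi_X(J_X(t))$ for some $t$. Since $\Phi_X$ is injective, $f=J_X(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The assertion on $\cS^kJ_W(t)$ follows from Lemma \ref{lem:shift}. By Lemma \ref{lem:abel}, Proposition \ref{prop:poly} and Theorem \ref{thm:crit}, $I(t)$ lies on $\cL_X$.

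The coefficient of $Q^\gamma$ in $I(t)$ is the restriction of $t_\gamma$ to $X$, plus a function of lower coefficients of $t$. Let $f\in\cL_X$, and suppose that $I(t)$ agrees with $f$ in degrees less than $N$. In degree $N$ they differ by Laurent polynomials. The map $K_G(W)\to K(X)$ is surjective, being restriction to an open subset of a smooth variety. So we can correct $t$ in degree $N$. By induction, $f=I(t)$ for some $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bundle}]
Let $G=GL_r$, and let $W$ be the total space of $V\otimes\C^r$. Since $V$ is a subbundle of a trivial bundle, $W$ is projective over an affine variety. Take $H$ to be an ample bundle from $M$, twisted by the determinant character. Then Convention \ref{conv} holds, with $X=Gr(r,V)$, $W^T=M$ and $\kappa(\lambda_i)=U_i^{-1}$.

For a genus-$0$ stable map $f:C\to M$ we have $H^0(C,f^*V(-x_0))=0$. By localization, $J$ is therefore given by \eqref{eq:J} for $M$, with the extra factor $\prod_ie\big(H^1(C,f^*V(-x_0))\lambda_i\big)$. So its coefficients are Laurent polynomials in the $\lambda_i$, and we may apply $\kappa$ to \eqref{eq:shift} factor by factor. If $k_i<0$, there is a factor $e(V\lambda_i)$. It is killed by $\kappa$, because $V\lambda_i$ has a nowhere vanishing section on $W^s$. The remaining terms give the stated series.
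\end{proof}

\section{The abelian/non-abelian correspondence}\label{sec:ab}

In this section $W$ is projective, and $\cL_W$ is its $T$-equivariant cone. We begin with a symmetry of this cone.

\begin{prop}\label{prop:hecke}
Let $t_j\in K_T(W)[q^{\pm1}]$, and let $a_j$ be cocharacters of $T$. Write $J_W(\sum_js_jt_j)=\sum_ns^nJ^{(n)}$. Then $\sum_ns^n\cS^{a(n)}J^{(n)}$ lies on $\cL_W$, over the ground monoid given by Theorem \ref{thm:proper}.
\end{prop}
\begin{proof}
Take the trivial gauge group and $A=T$. Combine Lemma \ref{lem:Gtrivial}, Proposition \ref{prop:poly} and Theorem \ref{thm:crit}.
\end{proof}

\begin{rmk}
Let $W$ be a point, $T=\C^*$ and $t=s\lambda$. The proposition says that
\[
(1-q)\sum_n\frac{q^{bn^2}(s\lambda)^n}{(1-q)\cdots(1-q^n)}
\]
lies on the cone of the point for every $b\in\Z$. This is a case of the theorem on admissible series in \cite[Section 6]{KoS}.
\end{rmk}

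We now prove Theorem \ref{thm:ab}. The ground monoid for $Y$ is $\Gamma_T=\Eff(W,T)\times\N^l$. The second factor records the auxiliary parameters, which have degree $1$. The group $\Wy$ acts trivially on that factor, and we extend $k$ to it by zero.

The ground monoid for $X$ is the image $\Gamma_G$ of $\Gamma_T$ in $H_2^G(W)\times\N^l$. It contains $\Eff(W,G)$, because $G$-bundles on $\Pp^1$ reduce to $T$ and $G$-stable points are $T$-stable. Write $I_T$ and $I_G$ for the series of Theorem \ref{thm:main} for the two groups.

If $t=\sum s_jt_j$ with $t_j\in K_G(W)[q^{\pm1}]$, then $I_T(t)$ is Weyl-invariant. Comparing the formulas gives $\mathsf M(I_T(t))=I_G(t)$. Together with Theorem \ref{thm:main}, this proves the last assertion of Theorem \ref{thm:ab}. A general Weyl-invariant point $F$ is harder. Its input involves monomials $Q^\gamma$ with $k(\gamma)\neq0$, and these change the factor $\omega_k$. We use Proposition \ref{prop:hecke} to remove them.

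\medskip
\emph{Step 1: lifting $F$ to $W$.} The surjection $K_T(W)\to K(Y)$ has a $\Wy$-equivariant linear section, by averaging. The map $I_T$ commutes with $\Wy$, acting on both coefficients and monomials. Use this section in the induction at the end of the proof of Theorem \ref{thm:main}. We obtain $F=I_T(t)$, where $t=\sum_\gamma Q^\gamma t_\gamma$ and $w(t_\gamma)=t_{w\gamma}$.

By Theorem \ref{thm:crit}, membership in $\cL_X$ can be checked degree by degree. So we may truncate $t$, and assume that $t=\sum_{j=1}^mQ^{\gamma_j}t_j$, with $\Wy$ permuting the terms. Put
\[
\gamma(n)=\sum_jn_j\gamma_j,\qquad k(n)=k(\gamma(n)),\qquad J_W\Big(\sum_js_jt_j\Big)=\sum_ns^nJ^{(n)}.
\]
Let $\epsilon$ be a new variable. By the definitions of $I_T$ and $\mathsf M$,
\begin{equation}\label{eq:mod}
\mathsf M(I_T(\epsilon t))=\frac1{|\Wy|}\,\pi_*\sum_{n,k'}\epsilon^{|n|}Q^{\gamma(n)}\,\kappa\big(\omega_{k'+k(n)}\,\cS^{k'}J^{(n)}\big),
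\end{equation}
where all monomials are mapped to $\Gamma_G$.

\medskip
\emph{Step 2: a $G$-equivariant input.} Apply Proposition \ref{prop:hecke} with $a_j=-k(\gamma_j)$, and substitute $s_j=\epsilon Q^{\gamma_j}$. Give $\epsilon$ the degree $c$ of Theorem \ref{thm:proper}. The substitution then does not decrease degrees. So it maps the ground monoid, with finite fibres, onto a ground monoid $\Gamma'$. We obtain a point
\[
f=\sum_n\epsilon^{|n|}Q^{\gamma(n)}\,\cS^{-k(n)}J^{(n)}\ \in\cL_W.
\]
The homomorphism $k$ vanishes on $\Gamma'$. Since $G$ is connected, $\Wy$ acts trivially on $\ker k=H_2(W)$, and hence on $\Gamma'$. The series $f$ is Weyl-invariant because $t$ is. So each of its coefficients is Weyl-invariant.

Write $f=J_W(t')$. The input $t'$ is unique, so its coefficients are Weyl-invariant too. By Lemma \ref{lem:weyl}, they lie in $K_G(W)[q^{\pm1}]$.

\medskip
\emph{Step 3: reduction.} Apply Theorem \ref{thm:main} to $t'$, over the monoid generated by $\Gamma_G$ and the image of $\Gamma'$. It shows that
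\[
I_G(t')=\frac1{|\Wy|}\,\pi_*\sum_k\kappa(\omega_k\,\cS^kf)
\]
lies on $\cL_X$. We have $\cS^k\cS^{-k(n)}=\cS^{k-k(n)}$. Putting $k'=k-k(n)$ identifies this series with \eqref{eq:mod}.

By Theorem \ref{thm:crit}, $\Phi_X\big(\mathsf M(I_T(\epsilon t))\big)$ has Laurent polynomial coefficients. The series $\mathsf M(I_T(\epsilon t))$ involves only monomials $\epsilon^iQ^\gamma$ with $\gamma\in\Gamma_G$ and $i\le\deg\gamma$. These form a monoid that maps to $\Gamma_G$ with finite fibres, so we may set $\epsilon=1$. Thus $\Phi_X(\mathsf M(F))$ has Laurent polynomial coefficients, and $\mathsf M(F)\in\cL_X$. This proves Theorem \ref{thm:ab}.

\appendix
\section{Facts about K-theory}\label{app:K}

\subsection{Power operations}
For a perfect complex $E$ on a stack $M$, the complex $E^{\boxtimes n}$ is $S_n$-equivariant, with the Koszul sign rule. The sum of these classes over $n$ takes addition in $K(M)$ to the induction product on $\bigoplus_nK([M^n/S_n])$, as in \cite{At}. Its logarithm is additive, so the operation extends to rational coefficients. It extends to series by the rule $(Q^\gamma q^iE)^{\boxtimes n}=Q^{n\gamma}q^{ni}E^{\boxtimes n}$.

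These operations are multiplicative. They commute with pull-back and, by the K\"unneth formula, with the proper push-forwards used above. These properties hold for complexes, and they follow for rational classes because each operation is polynomial. The Koszul complex shows that $e(\bigoplus_j\mathrm{pr}_j^*N)=e(N)^{\boxtimes n}$, equivariantly for $S_n$.

To define $t(L)^{\boxtimes n}$, regard the coefficients of $t$ as classes on $[W/(G\times A)]\times B\C^*$. Then pull back $t^{\boxtimes n}$ by the evaluation maps and the cotangent lines.

\subsection{Localization}
If a vector bundle $E$ has only nonzero $\C^*$-weights, then the lowest coefficient of $e(E)$ in $q$ is a line bundle up to sign. So $e(E)$ is invertible in $K(\!(q)\!)$.

We use the K-theoretic form of the virtual localization formula of \cite{GP}; see \cite{Qu,KS}, and \cite{AKLPR} for derived fixed loci. Let $M$ be a quasi-smooth Deligne--Mumford stack with a torus action, and let $\ev$ be a proper equivariant map from $M$ to a smooth variety. The tangent complex of the fixed locus is the fixed part of that of $M$. Assume that the moving part $N$ has a resolution by vector bundles. Then
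\begin{equation}\label{eq:loc}
\ev_*E=\ev_*\big(E|_{\text{fixed locus}}\,/\,e(N)\big)
\end{equation}
after inverting the nonzero elements of the representation ring. Our moduli stacks carry projective families of curves, so the resolutions exist just as for stable maps.

In Proposition \ref{prop:poly} we localize only for $\C^*$, and keep the equivariance for $A$. This version follows by applying \eqref{eq:loc} for $A\times\C^*$ to $M$, and for $A$ to the $\C^*$-fixed locus. The next lemma then lets us remove the denominators coming from $A$.

\subsection{Restriction to the torus}

\begin{lem}\label{lem:weyl}
Under Convention \ref{conv}, the following hold.
\begin{enumerate}
\item $K_T(W)$ is torsion free over $R(T)$, and it injects into $K_T(W^T)$. The same is true for any torus acting on a smooth projective variety.
\item For a parabolic subgroup $P\supset T$ and $g\in K_P(W)$,
\[
\Res_T\Ind_P^Gg=\sum_{w\in\Wy/\Wy_P}w\big(g/e(\mathfrak g/\mathfrak p)\big).
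\]
\item $\Ind_B^G(\omega_0\Res_Tg)=|\Wy|\,g$ for $g\in K_G(W)$, and $\Res_T$ identifies $K_G(W)$ with $K_T(W)^\Wy$.
\end{enumerate}
\end{lem}
\begin{proof}
A generic cocharacter that contracts $W_0$ gives a Bia\l ynicki-Birula stratification of $W$ by affine bundles over the components $Z$. The Euler classes of the normal bundles of the strata are not zero divisors. So the localization sequences are short exact, and $K_T(W)$ is an iterated extension of the free modules $K(Z)\otimes R(T)$. The kernel of restriction to $W^T$ is torsion, which gives (1).

Part (2) is the localization formula on the first factor of $G\times_PW\cong G/P\times W$. For (3), note that $\omega_0=e(\mathfrak g/\mathfrak b)$. The first formula follows from the projection formula, since $G/B$ has Euler characteristic $|\Wy|$. If $g\in K_T(W)$ is invariant, then (2) gives $\Res_T\Ind_B^G(\omega_0g)=|\Wy|\,g$.
\end{proof}

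\section{Computing the virtual normal bundles}\label{app:normal}

\subsection{A stable map with leaves}\label{app:tree}
We prove Proposition \ref{prop:fixed}. An object other than a single leaf consists of a stable map $(C^0,x_0,y_1,\dots,y_r)\to X$, on which $v=0$, and leaves $D_1,\dots,D_r$. It is fixed exactly when each leaf is fixed. So gluing identifies the points and automorphism groups of $\bigsqcup F_{r,d}$ with those of the rest of the fixed locus. It remains to compare tangent complexes, using \eqref{eq:tangent}.

The complex $\mathrm{Def}$ is an extension of the corresponding complexes for $C^0$ and the leaves, and of the lines $T_{y_j}C^0\otimes T_\infty D_j$ that smooth the nodes. The tangent line of $D_j$ at $0$ has character $q^{-1}$, so its tangent line at $\infty$ has character $q$. The smoothing lines are therefore $qL_j^{-1}$.

The two middle complexes in \eqref{eq:tangent} combine to give $R\Gamma(C^0,f^*T_X)$ on $C^0$. They are glued to the corresponding complexes of the leaves along $T_X$ at the nodes. This is the tangent complex of the fibre product over $X^r$.

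For the last complex, use the sequence
\[
0\to\bigoplus_j\omega_{D_j}^{-1}(-2y_j)\to\cT\to\omega_{C^0}^{-1}\Big(-2x_0-\sum_jy_j\Big)\to0.
\]
The left term is the bundle $\cT$ of the separate leaves. The right term contributes $\mathcal V_r$, multiplied by the character by which $v$ is scaled. That character is $q$, because $\partial_x$ has character $q^{-1}$ under rotation and $v$ is invariant under the combined action.

Thus the gluing map identifies the tangent complex of $F_{r,d}$ with the fixed part. It is therefore \'etale over the fixed locus, and so it is an isomorphism onto an open and closed part of it. The moving part is the one stated.

\subsection{A section with a bubble}\label{app:leaf}
We prove Lemma \ref{lem:shift}. First let $k=0$. For stable $(n,d)$, a fixed map is a constant section with a stable map to $W$ attached over $0$. The locus $F_{d,n}$ is $\bM_{0,1+|n|}(W,d)$, divided by the permutations of the markings of each colour. Its normal bundle is $q^{-1}+q^{-1}L_0^{-1}$, which comes from moving and from smoothing the node. Hence
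\[
\frac{1-q}{e(N)}=\frac1{1-qL_0}.
\]
The two unstable cases contribute $1-q$ and $t$. This gives \eqref{eq:J}.

For general $k$, it suffices by Lemma \ref{lem:weyl} to restrict to each component $Z$ of $W^T$. The coordinate $x$ has character $q$. So the fibre of $\sO(a\cdot0)$ at $0$ has character $q^{-a}$, and
\begin{equation}\label{eq:line}
R\Gamma(\Pp^1,\sO(a\cdot0))-1=\sum_{j\le a}q^{-j}-\sum_{j\le0}q^{-j}.
\end{equation}
In particular, the action of $T\times\C^*$ on the fibre of $E_k$ over $0$ is obtained from the action of $T$ on $W$ by the substitution $\lambda\mapsto\lambda q^{-k}$.

Apply \eqref{eq:loc} for $T$ to $F_{\beta,n}$. A $T$-fixed point lying over $Z$ consists of the constant section $\sigma$ through a point of $Z$, together with a $T$-fixed stable map attached over $0$ (or one of the two unstable configurations). The section has class $\sigma_Z(k)$, so the attached map has class $d=\beta-\sigma_Z(k)$. These fixed loci are the same as the ones that compute $\cJ_d|_Z$ for $k=0$.

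Restricting the push-forward to $Z$ multiplies each residue by $e(N_Z)$. So the residue is governed by the moving part of
\[
\big[R\Gamma(\Pp^1,\sigma^*N_Z)-N_Z\big]+\big[T_{\bM_{0,1+|n|}(W,d)}-T_W|_0+q^{-1}+q^{-1}L_0^{-1}\big].
\]
The second bracket and the insertions live over $0$. They are obtained from those for $k=0$ by the substitution $\lambda\mapsto\lambda q^{-k}$. The same is true in the unstable cases, where the second bracket is $q^{-1}$ or $0$. This substitution is an automorphism of the character lattice of $T\times\C^*$, so it respects the fixed and moving parts.

The first bracket is entirely moving, and it vanishes for $k=0$. By \eqref{eq:line}, its Euler class is $\prod_\chi(N_{Z,\chi})_{\chi(k)}$. Every residue is a rational function of $\lambda$ and $q$, and summing the residues gives
\[
\cJ_\beta|_Z=\frac{\cJ_d|_Z(\lambda q^{-k})}{\prod_\chi(N_{Z,\chi})_{\chi(k)}}.
\]
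This is \eqref{eq:shift}.

\end{document}
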